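\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[textwidth=16cm,hcentering,top=2cm,bottom=2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\g}{\mathbf g}
\newcommand{\T}{\mathbf T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\D}{\mathbf D}
\newcommand{\R}{\mathbf R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title[Rigidity with nonnegative scalar potentials]
{Rigidity of rotating black holes with nonnegative scalar potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
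We prove that a stationary, axisymmetric, asymptotically flat black
hole with a connected nondegenerate horizon has no scalar hair if the
potential is nonnegative. The field may take values in any Riemannian
manifold, and the angular momentum is unrestricted. This extends to
rotating black holes the theorem proved in spherical symmetry by
Heusler, Bekenstein, and Sudarsky. The proof adapts the area comparison
by which A.~F.~Radu identifies the Kerr metric at the limit of the
Harrison family. A potential destroys the Harrison transformation, so
we express the two sides of that comparison as inequalities for the
horizon mass and prove them in the original metric. The main step
sweeps the exterior by null geodesics with the twist of a principal
congruence of Kerr. The two inequalities together force the energy
density to vanish on the horizon, and unique continuation then makes
the field constant.
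\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

The no-scalar-hair conjecture asserts that an isolated black hole in
equilibrium cannot support a nonconstant stationary scalar field whose
potential energy is nonnegative. Coupling such a field to gravity
should therefore add no black holes to the Kerr family. The question
includes Higgs and axion potentials, as well as many scalar--tensor
theories written in the Einstein frame. See~\cite{CCH}
and~\cite{HRreview} for surveys.

The classical arguments integrate the field equation against the field
or against the derivative of the potential. In this way
Bekenstein~\cite{Bekenstein72}, Hawking~\cite{Hawking}, and Sotiriou and
Faraoni~\cite{SF} exclude hair, also for rotating black holes, when the
potential satisfies a condition such as $\Phi V'(\Phi)\ge0$ or
$V''\ge0$. These conditions fail already for a double well.
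Heusler~\cite{Heusler95} treats rotating black holes with an arbitrary
target manifold and $V=0$.

For general $V\ge0$ the conjecture was proved in spherical symmetry by
Heusler~\cite{Heusler92}, Bekenstein~\cite{Bekenstein95}, and
Sudarsky~\cite{Sudarsky}. To our knowledge the rotating case has
remained open, even for one real field. The uniqueness proof of
Carter~\cite{Carter} and Robinson~\cite{Robinson} uses the area element
of the Killing orbits as a harmonic coordinate, and a potential makes
this function superharmonic. It also violates the strong energy
condition.

The vacuum theory has recently advanced in two directions. Han, Khuri,
Weinstein, and Xiong~\cite{HKWX} exclude disconnected axisymmetric
horizons. A.~F.~Radu~\cite{Radu} identifies a smooth stationary black
hole with Kerr near infinity, by applying the Harrison
transformation~\cite{Harrison} and comparing null focusing with the
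area--charge inequality in the limiting metric. Huang, Li, Li, and
Zhu~\cite{HLLZ} carry this comparison to the bifurcation sphere and
obtain the whole Kerr exterior. All of these arguments depend on
structure that is absent when $V\ne0$.

We show that Radu's comparison survives the loss of the transformation,
and use it to prove the conjecture in the setting of the
Carter--Robinson theorem. No condition is placed on the size of the
field, the angular momentum, the target, or the shape of the potential.

\subsection{Assumptions and the main result}\label{subsec:assumptions}

Let $(\mathcal N,\langle\cdot,\cdot\rangle)$ be a Riemannian manifold
and let $V:\mathcal N\to[0,\infty)$ be smooth. We consider a
four-dimensional Lorentz metric $\g$ of signature $(-,+,+,+)$ and a map
$\Phi$ into $\mathcal N$ satisfying
\begin{equation}\label{eq:field}
 \R_{\alpha\beta}
 =\langle\partial_\alpha\Phi,\partial_\beta\Phi\rangle
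     +V(\Phi)\g_{\alpha\beta},\qquad
 \D^\alpha\partial_\alpha\Phi=\operatorname{grad}V(\Phi).
\end{equation}
Here $\R_{\alpha\beta}$ is the Ricci tensor, and $\D$ includes the
pullback of the connection of $\mathcal N$. Put
$\Sigma=\{\mathbf x\in\mathbb R^3:|\mathbf x|\ge1\}$ and
$\cS=\partial\Sigma$, and let $(r,\theta,\phi)$ be spherical
coordinates. The orbit surface $Q$ is the quotient of $\Sigma$ by the
rotations in $\phi$.

\medskip\noindent
AX. (Axisymmetric exterior.)
The exterior is $\mathbb R\times(\Sigma\setminus\cS)$, the fields
$\T=\partial_t$ and $\Z=\partial_\phi$ preserve $\g$ and $\Phi$, and
\begin{equation}\label{eq:metric}
 \g=-n^2\mathrm dt^2+s^2(\mathrm d\phi-w\,\mathrm dt)^2+q,
\end{equation}
where $q$ is a Riemannian metric on $Q$. The slice metric
$h=q+s^2\mathrm d\phi^2$ and the fields $n,w,\Phi$ are smooth on
$\Sigma$, and $n>0$ off $\cS$.

\medskip\noindent
BS. (Bifurcation sphere.)
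On the double of $\Sigma$ along $\cS$, the fields $h,w,\Phi$ extend
smoothly by even reflection and $n$ extends smoothly by odd reflection.
On $\cS$ the surface gravity $\kappa=|\nabla n|$ is a positive constant
and the angular velocity $\Omega=w$ is constant.

\medskip\noindent
AF. (Asymptotic flatness.)
As $r\to\infty$,
\[
 h_{ij}=\delta_{ij}+O_2(r^{-1}),\qquad n=1+O_2(r^{-1}),\qquad
 w=O_2(r^{-3}).
\]
The subscript means that each of the first two derivatives gains a
power of $r^{-1}$.

\medskip
The form \eqref{eq:metric} expresses integrability of the planes
orthogonal to $\T$ and $\Z$. For an invariant field this integrability
follows from \eqref{eq:field} by the circularity theorem, see~\cite{CCH}.
The theorem of Carter and Robinson states that a vacuum metric
satisfying AX, BS, and AF is a subextremal Kerr
exterior~\cite{Carter,Robinson,CC}.

\begin{theorem}\label{thm:main}
Let $(\g,\Phi)$ solve \eqref{eq:field} with $V\ge0$, and assume AX, BS,
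and AF. Then $\Phi$ is constant, its value is a zero of $V$, and the
exterior is isometric to a subextremal Kerr exterior.
\end{theorem}

Neither the sign of $V$ nor the invariance of $\Phi$ can be dropped.
There are static hairy black holes for potentials taking negative
values~\cite{BL}, and rotating ones with a massive complex field whose
phase depends on $t$ and $\phi$~\cite{HR,CSR}. The theorem does not
address degenerate or disconnected horizons. Unlike
\cite{Radu,HLLZ}, it assumes axial symmetry.

\subsection{Main ideas}\label{subsec:ideas}

Rotation is the essential difficulty. For a static solution the slice
has nonnegative scalar curvature and the lapse is superharmonic, so the
capacity of the horizon is at least the mass. Under the usual decay
conditions this is the equality case of Bray's mass--capacity
inequality~\cite{Bray}. Rotation contributes to the lapse equation with
the opposite sign, and we need inequalities that are sharp on the whole
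Kerr family.

They are suggested by~\cite{Radu}. Let $4\pi R^2$ be the area of $\cS$
and $J$ the angular momentum, and write
\[
 M_H=\kappa R^2+2\Omega J
\]
for the Komar mass of the horizon. In vacuum, the limiting Harrison
metric has electric charge $M_H$ and gives $\cS$ the area
$\pi R^2(1+4\Omega^2M_H^2)$. Null focusing bounds this area above by
$4\pi M_H^2$, and the area--charge inequality~\cite{Gibbons,DJR} bounds
it below by the same number, as in~\cite{Radu,HLLZ}. The two bounds can
be written
\begin{equation}\label{eq:comparison}
 2M_H\ge\frac R{\sqrt{1-\Omega^2R^2}},\qquad
 2M_H\le\frac R{\sqrt{1-\Omega^2R^2}}.
\end{equation}
These statements involve only the original metric. We prove both for
every $V\ge0$, the second with a remainder that controls the energy
density on $\cS$.

To do so we replace each object in the transformed spacetime by its
counterpart in the original one. In the equality case of~\cite{Radu},
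the null cones correspond to a principal null congruence of Kerr. This
congruence twists. In Boyer--Lindquist coordinates, with
$\zeta=\cos\theta$, its rays have angular momentum and beam area
\[
 L=a(1-\zeta^2),\qquad A=r^2+a^2\zeta^2,
\]
and $r$ is affine. A twisting congruence does not generate a null
hypersurface, so causal boundaries will not produce it. In axial
symmetry, however, a null geodesic with angular momentum $L$ projects
to a geodesic of a metric $q_L$ on $Q$. Suppose we displace such a
geodesic so as to sweep out the Kerr beam area, and change $L$ as in
Kerr. The null energy condition makes the displaced curve convex for
the new metric, so it is a barrier for the next geodesic. Iterating
from both poles gives the sweep of Proposition~\ref{prop:sweep}. The
sweep may leave gaps, which only improve the estimates.

The counterpart of the Harrison Maxwell field is $\mathrm d\T^\flat$,
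which solves the Maxwell equations in vacuum~\cite{Wald}. The potential
gives it a charge density of one sign, and consequently a class of
trial fields has Maxwell action at most $4M_H$. We choose a trial field
aligned with the sweep by solving a linear elliptic equation. Its
action is bounded below by a one-dimensional integral on each ray, and
this gives the first inequality in \eqref{eq:comparison}. For the
second, the order of the rays yields a Riccati inequality for their
slopes at the horizon, which we integrate against the Kerr redshift
factor. The resulting estimate is of the same type as the area--charge
inequality and the area--angular momentum inequality of~\cite{HAC}.
Closing a uniqueness proof with two opposite inequalities goes back to
Israel~\cite{Israel}.

Section~\ref{sec:orbit} states the two inequalities and deduces
Theorem~\ref{thm:main}. Section~\ref{sec:focusing} constructs the sweep.
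Sections~\ref{sec:lower} and~\ref{sec:upper} prove the lower and upper
bounds. The appendix contains the estimates that keep the rays in a
compact family.

\section{The orbit surface and the horizon}\label{sec:orbit}

We record the field equations on $Q$ and at its inner boundary, and
then reduce the theorem to two propositions. The boundary of $Q$
consists of the horizon arc $H$ and two half-axes, which meet $H$ at
its poles. Gradients, divergences, norms, and integrals refer to $q$
unless stated otherwise. Reversing $\phi$ if necessary, we assume
$\Omega\ge0$.

\subsection{The reduced equations}

The Ricci tensor in \eqref{eq:field} equals $V\g$ on the span of $\T$
and $\Z$. With $\Theta=s^3n^{-1}\nabla w$, these three equations read
\begin{equation}\label{eq:reduced}
 \begin{gathered}
 \Div(s\nabla n)=\tfrac12\Theta\cdot\nabla w-nsV,\qquad
 \Div(n\nabla s)=-\tfrac12\Theta\cdot\nabla w-nsV,\\
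 \Div\Theta=0.
 \end{gathered}
\end{equation}
The slice is maximal, and the Hamiltonian constraint gives its scalar
curvature as
\begin{equation}\label{eq:constraint}
 R_h=\frac{s^2|\nabla w|^2}{2n^2}+2\mu,\qquad
 \mu=\tfrac12|\nabla\Phi|^2+V(\Phi)\ge0.
\end{equation}
We also use the null energy condition, $\R(\ell,\ell)\ge0$ for null
$\ell$, which is immediate from \eqref{eq:field}.

\subsection{The horizon identities}

The double of $Q$ along the axis is a smooth surface, namely the union
of the meridians $\phi=0$ and $\phi=\pi$, and the axis is a geodesic in
it. Let $x$ be arclength on the doubled horizon, extended to be
constant on the gradient lines of $n$. Near $H$ we write
\[
 q=\alpha^2\mathrm dn^2+b^2\mathrm dx^2,\qquad
 \rho=\frac{n^2}{2\kappa}.
\]
By BS the fields $\alpha,b,s,w,\Phi$ are even in $n$, hence smooth in
$(\rho,x)$, and $\kappa\alpha=b=1$ on $H$. Smoothness at $H$ will
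always refer to the coordinates $(\rho,x)$.

Define the area coordinate $z\in[-R^2,R^2]$ by
$\mathrm dz=s|_H\,\mathrm dx$, increasing towards the pole $\theta=0$.
On $H$ put
\[
 X=s^2,\qquad \varpi=-\tfrac12X\partial_\rho w.
\]
The metric of $\cS$ is $X^{-1}\mathrm dz^2+X\mathrm d\phi^2$. Its Gauss
curvature $K$ and its regularity at the poles are expressed by
\begin{equation}\label{eq:profile}
 K=-\tfrac12X_{zz},\qquad X(\pm R^2)=0,\qquad X_z(\pm R^2)=\mp2.
\end{equation}
The flux of $\Theta$ from $H$ into $Q$ is $-2\varpi\,\mathrm dz$, and
the angular momentum is $J=\frac14\int_H\varpi\dd z$. Multiply
$\Div\Theta=0$ by $w$, by $(w-\Omega)_+$, and by $(-w)_+$, and
integrate. The axis and infinity contribute nothing, so
\begin{equation}\label{eq:twist}
 \int_Q\Theta\cdot\nabla w=8\Omega J,\qquad 0\le w\le\Omega.
\end{equation}

The sphere $\cS$ is totally geodesic in $(\Sigma,h)$. If $\nu$ is its
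unit normal, the parallel surface at distance $d$ has relative area
element $1-\frac12\Ric_h(\nu,\nu)d^2+O(d^4)$, and the Gauss equation
gives $\Ric_h(\nu,\nu)=\frac12R_h-K$. Since $n=\kappa d+O(d^3)$,
equation \eqref{eq:constraint} yields
\begin{equation}\label{eq:area-expansion}
 \frac{sb}{s|_H}
 =1+\frac\rho\kappa\Bigl(K-\mu-\frac{\varpi^2}X\Bigr)+O(\rho^2).
\end{equation}

\subsection{The two mass inequalities}

The first inequality takes the place of the upper area bound in the
Harrison metric. It is proved in Section~\ref{sec:lower}.

\begin{proposition}\label{prop:lower}
Under the hypotheses of Theorem~\ref{thm:main} we have $\Omega R<1$ and
\[
 2M_H\ge\frac R{\sqrt{1-\Omega^2R^2}}.
\]
\end{proposition}

The second takes the place of the area--charge inequality. It is proved
in Section~\ref{sec:upper}.

\begin{proposition}\label{prop:upper}
Under the same hypotheses, with $r_+=R\sqrt{1-\Omega^2R^2}$,
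\[
 \frac{4r_+}{R^2}M_H
 +\int_H\frac{r_+^2+\Omega^2z^2}{R^2}\,\mu\dd z\le2.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:lower} says that $4r_+M_H/R^2\ge2$, so
Proposition~\ref{prop:upper} forces $\mu=0$ on $\cS$. Thus $\Phi$ has a
constant value $\Phi_0$ on $\cS$ and $V(\Phi_0)=0$. As $V\ge0$, its
gradient also vanishes at $\Phi_0$.

Give $\tau$ the period $2\pi/\kappa$. By BS, the Riemannian metric
$\widehat g=n^2\mathrm d\tau^2+h$ and the map $\Phi$ are smooth on
$\mathbb R^2\times\mathbb S^2$, with $\cS$ at the origin of the first
factor. On invariant functions the wave operator of $\g$ is the
Laplacian $\widehat\Delta$ of $\widehat g$. Near a point mapped to
$\Phi_0$, and in target coordinates centred there, \eqref{eq:field}
therefore implies
\begin{equation}\label{eq:differential-inequality}
 |\widehat\Delta\Phi|\le C(|\Phi|+|\nabla\Phi|).
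\end{equation}
Suppose $\Phi=\rho^k\Phi_k(x)+O(\rho^{k+1})$ for some $k\ge1$. Then
$\widehat\Delta\Phi=2\kappa k^2\rho^{k-1}\Phi_k+O(\rho^k)$, while the
right side of \eqref{eq:differential-inequality} is $O(\rho^{k-1/2})$.
Hence $\Phi_k=0$, and by induction $\Phi$ agrees with $\Phi_0$ to
infinite order on $\cS$.

Aronszajn's theorem~\cite{Aronszajn} states that a solution of
\eqref{eq:differential-inequality} with a zero of infinite order
vanishes near that point. The set where $\Phi$ agrees with $\Phi_0$ to
infinite order is thus open as well as closed, and $\Phi\equiv\Phi_0$.
The metric is vacuum, and the Carter--Robinson theorem identifies it.
\end{proof}

\section{Null focusing with twist}\label{sec:focusing}

We construct the family of rays used in both propositions. Since
$\Omega R<1$ is not yet known, fix $R_0\in(0,R]$ with $\Omega R_0<1$.
Fix also $0<\eps<1/4$, and put
\[
 a=\Omega R_0^2,\qquad r_+=\sqrt{R_0^2-a^2},\qquad
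 r_\eps=\sqrt{R_0^2-a^2(1-\eps)^2}.
\]
To a label $\zeta\in[\eps,1-\eps]$ we attach the quantities
\begin{equation}\label{eq:labels}
 \begin{gathered}
 y=a\zeta,\qquad L=a\bigl((1-\eps)^2-\zeta^2\bigr),\qquad
 e=1-\Omega L,\\
 A_\zeta(\lambda)=(r_\eps+\lambda)^2+y^2+\eps\lambda^2.
 \end{gathered}
\end{equation}
They satisfy
\begin{equation}\label{eq:label-relations}
 0\le L\le a,\qquad e\ge1-\Omega a>0,\qquad
 \frac{\mathrm dL}{\mathrm d\zeta}=-2y,\qquad A_\zeta(0)=eR_0^2.
\end{equation}

\subsection{Displacing a null geodesic}

A null geodesic with tangent $\ell$ and affine parameter $\lambda$,
normalized by $\g(\ell,\T)=-1$ and $\g(\ell,\Z)=L$, projects to a curve
$\gamma$ in $Q$ with
\begin{equation}\label{eq:motion}
 \nabla_{\dot\gamma}\dot\gamma=\tfrac12\nabla U_L,\qquad
 |\dot\gamma|^2=U_L,\qquad
 U_L=\frac{(1-Lw)^2}{n^2}-\frac{L^2}{s^2}.
\end{equation}
Dots denote derivatives in $\lambda$. Where $U_L>0$, these curves are
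exactly the geodesics of $q_L=U_Lq$. We parametrize other curves in
this region by the same rule $|\dot\gamma|^2=U_L$, so that their
$q_L$-length is $\int U_L\dd\lambda$.

Factor the potential in \eqref{eq:motion} as
\[
 U_L=n^{-2}u_Lu_L^*,\qquad u_L=1-L(w+n/s),\qquad u_L^*=1-L(w-n/s).
\]
The functions $w\pm n/s$ are the light-ring potentials of~\cite{CH}.
For $0\le L\le a$ we have $u_L^*\ge1-\Omega a$ by \eqref{eq:twist}, so
$U_L$ has the sign of $u_L$. The same bounds give
$\partial_LU_L\le0$. The potential $V$ cancels from the difference of
the first two equations in \eqref{eq:reduced}. Combining that
difference with the third equation, we find
\begin{equation}\label{eq:u-equation}
 \Div(s^2\nabla u_L)=\Theta\cdot\nabla u_L.
\end{equation}

The Killing field $\xi=\Z+L\T$ is orthogonal to $\ell$ and has length
$\sigma=ns\sqrt{U_L}$. If $\gamma$ moves with normal speed $j$, we call
$A=\sigma j$ the \emph{beam area} of the variation. The next lemma is a
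form of the Sachs optical equations~\cite{Sachs} for variations whose
curves need not be geodesics.

\begin{lemma}\label{lem:displacement}
Let $\gamma$ be a geodesic of $q_L$ with $q$-unit normal $\nu$. Let
$\gamma_t$ be a variation towards $\nu$ with beam area $A>0$, and let
$L_t=L+2yt+O(t^2)$. The derivative at $t=0$ of the curvature of
$\gamma_t$ towards $\nu$, measured in $q_{L_t}$, is a positive multiple
of $\mathcal JA$, where $\mathcal J$ is an inhomogeneous linear
operator with leading term $\ddot A$, and
\begin{equation}\label{eq:displacement}
 \mathcal JA\ge\ddot A-\frac{\dot A^2+4y^2}{2A}.
\end{equation}
\end{lemma}

\begin{proof}
Lift $\gamma$ to a null geodesic. The bundle $\ell^\perp/\ell$ has the
orthonormal frame $E_1=\xi/\sigma$, $E_2=\nu$, with
$\dot E_1=\beta E_2$ and $\dot E_2=-\beta E_1$ for some function
$\beta$. Jacobi fields in this bundle satisfy $\ddot Y+\mathcal RY=0$,
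where $\mathcal R$ is symmetric with trace $\R(\ell,\ell)$. Since $\xi$
is a Jacobi field,
\begin{equation}\label{eq:Killing-Jacobi}
 \mathcal R_{11}=\beta^2-\ddot\sigma/\sigma,\qquad
 \mathcal R_{12}=-\dot\beta-2\beta\dot\sigma/\sigma.
\end{equation}

Consider first a variation through geodesics of $q_{L_t}$, and lift it.
After a time translation of the lifts, its variation field is
orthogonal to $\ell$ and defines a Jacobi field $Y=kE_1+jE_2$. The
lifts satisfy $\g(\ell_t,\xi)=L_t-L$. Differentiating this identity and
using the Killing equation gives
\begin{equation}\label{eq:Wronskian}
 2y=\g(\dot Y,\xi)-\g(Y,\dot\xi)
   =\sigma\dot k-\dot\sigma k-2\beta\sigma j.
\end{equation}
The second component of the Jacobi equation is
\[
 \ddot j+2\beta\dot k+\dot\beta k-\beta^2j
   +\mathcal R_{12}k+\mathcal R_{22}j=0.
\]
Eliminate $k$ and $\mathcal R_{12}$ by \eqref{eq:Killing-Jacobi} and
\eqref{eq:Wronskian}, put
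$\mathcal R_{22}=\R(\ell,\ell)-\mathcal R_{11}$, and multiply by
$\sigma$. The result is $\mathcal JA=0$, where $j=A/\sigma$ and
\[
 \mathcal JA=\ddot A-2\dot\sigma\,\frac{\mathrm dj}{\mathrm d\lambda}
   +\bigl(2\beta^2+\R(\ell,\ell)\bigr)A+4\beta y.
\]

For a general variation, the derivative of the curvature is an
inhomogeneous linear second-order expression in $A$ with positive
leading coefficient. Its zeros are the variations through geodesics,
which have arbitrary Cauchy data at any point. It is therefore a
positive multiple of $\mathcal JA$. Finally,
$4A\dot\sigma\,\mathrm dj/\mathrm d\lambda\le\dot A^2$,
$2\beta^2A+4\beta y\ge-2y^2/A$, and $\R(\ell,\ell)\ge0$. This proves
\eqref{eq:displacement}.
\end{proof}

For the area in \eqref{eq:labels} the lemma gives the strict inequality
\begin{equation}\label{eq:strict}
 \mathcal JA_\zeta\ge2\eps A_\zeta(0)/A_\zeta>0.
\end{equation}

\subsection{Rays from the horizon}

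The horizon is at infinite $q_L$-distance, but the geodesic equation is
regular there. Along a graph $x=x(\rho)$ with slope $x'$, away from the
poles unless $L=0$, the length element is
\begin{equation}\label{eq:length-element}
 \frac{\sqrt{n^2U_L}}{2\kappa\rho}
 \sqrt{\kappa^2\alpha^2+2\kappa\rho b^2x'^2}\dd\rho
 =\Bigl(\frac e{2\kappa\rho}+\mathcal L(\rho,x,x',L)\Bigr)\mathrm d\rho.
\end{equation}
Here $\mathcal L$ is smooth up to $\rho=0$ and $\mathcal L_{x'x'}>0$.
The singular term does not depend on the graph, so geodesics solve an
equation
\begin{equation}\label{eq:graph-equation}
 x''=\mathcal G(\rho,x,x',L)
\end{equation}
with $\mathcal G$ smooth up to $\rho=0$. For a family of graphs, the
parametrization and the beam area are given by
\begin{equation}\label{eq:graph-area}
 (\kappa\alpha\dot\rho)^2=n^2U_L-2\kappa\rho b^2x'^2\dot\rho^2,\qquad
 A=sb\,\kappa\alpha\dot\rho\,|\partial_tx|.
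\end{equation}
In particular $\dot\rho$ is smooth and equals $e$ on $H$. We take
$\lambda=0$ on $H$. The \emph{reduced length} $\mathfrak l$ of a curve
starting on $H$ as a smooth graph is the limit, as $\rho_1\to0$, of its
length from the level $\rho_1$ onwards plus $(e/2\kappa)\log\rho_1$.

The following facts are proved in Appendix~\ref{app:rays}. A geodesic
is called stable if its second variation is nonnegative for compactly
supported variations.

\begin{lemma}\label{lem:rays}
The following hold uniformly for $0\le L\le a$.

\textup{(i)} Let $I\subset H$ be a closed interval containing no pole,
or let $I=H$ and $L=0$. There are $\rho_0,C>0$ such that a geodesic of
$q_L$ with $\dot\rho\le0$ at a point of $\{\rho\le2\rho_0,\ x\in I\}$
descends to $H$. A geodesic which starts in
$\{\rho<\rho_0,\ x\in I\}$ and later reaches $\rho=2\rho_0$ extends
backwards to $H$, and it begins as a smooth graph over $[0,\rho_0]$
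with $|x'|\le C$.

\textup{(ii)} There is $r_1$ such that $r^2$ is strictly convex in
$\lambda$ along geodesics of $q_L$ in $\{r\ge r_1\}$. A geodesic
crossing $r=r_1$ outwards reaches radius $r$ after affine length
$r+o(r)$, with $\dot\gamma=\nabla r/|\nabla r|+o(1)$. The errors are
uniform as $r\to\infty$.

\textup{(iii)} Let $\mathcal K$ be a compact subset of the interior of
$Q$ and $\mathcal K'$ a compact neighbourhood of it in the interior.
There is $c_0>0$ such that $u_L\ge c_0$ on $\gamma\cap\mathcal K$ for
every stable geodesic $\gamma$ of $q_L$ whose ends lie outside
$\mathcal K'$.
\end{lemma}

\subsection{The sweep}

Fix a large radius $r_*$. An \emph{$L$-ray} is a geodesic of $q_L$ which
avoids the axis, starts on $H$ as a smooth graph, and ends on the outer
arc $\{r=r_*\}$. For an integer $N$ put
\[
 \delta=\frac{1-2\eps}N,\qquad \zeta_k=1-\eps-k\delta
       \qquad(0\le k\le N).
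\]
The constants in $O(\delta)$ and $O(\delta^2)$ may depend on $R_0$,
$\eps$, and $r_*$, but not on $k$ or $N$.

\begin{proposition}\label{prop:sweep}
For all sufficiently large $r_*$, and then all sufficiently large $N$,
there are compact regions $D_0\supset\dots\supset D_N$ disjoint from
the axis and a Lipschitz function $\zeta:D_0\to[\eps,1-\eps]$ with the
following properties.

\textup{(a)} The region $D_k$ is bounded by an arc of $H$, a part of the
outer arc, and two disjoint embedded $L(\zeta_k)$-rays $\gamma_k^\pm$.
These start at $z=\pm R_0^2\zeta_k$, and $\zeta=\zeta_k$ on them.

\textup{(b)} For $k<N$, each $\gamma_k^\pm$ borders a strip in $D_k$
foliated by curves $\Gamma_t$, $0\le t\le\delta$, which run from
$z=\pm R_0^2(\zeta_k-t)$ to the outer arc. The foliation is smooth, with
bounds independent of $k$ and $N$, and $\zeta=\zeta_k-t$ on $\Gamma_t$.
The region $D_{k+1}$ lies between the two curves $\Gamma_\delta$. Off the
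strips, $\zeta$ is locally constant.

\textup{(c)} With $L=L(\zeta)$ we have $u_L>0$ on $D_0$, and on each
curve $\Gamma_t$
\[
 \frac\sigma{|\nabla\zeta|}=(1+O(\delta))A_\zeta(\lambda).
\]
There is no error term on $\Gamma_0=\gamma_k^\pm$.
\end{proposition}

\begin{proof}
In this proof $o(\cdot)$ refers to $r_*\to\infty$. The constants $C$
and $c_0$ may depend on $R_0$ and $\eps$, but not on $r_*$ or $N$.

We begin with the minimization used at every step. Let
$D'\subset\{r\le r_*\}$ be bounded by an arc of $H$, a part of the outer
arc, and two sides which are convex for $q_L$, and suppose $u_L>0$ on
$D'$. The outer arc is strictly convex by Lemma~\ref{lem:rays}(ii), and
$H$ is infinitely far away. Any two points of $D'\setminus H$ are
therefore joined by a shortest path, which is a geodesic. Let $\Gamma$
be a curve in $D'$ starting on $H$ as a smooth graph and ending on the
outer arc. Join its outer endpoint to points of $\Gamma$ tending to $H$.
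By Lemma~\ref{lem:rays}(i) these geodesics extend to $H$ with bounded
slopes, and the upper limit of their reduced lengths is at most
$\mathfrak l(\Gamma)$. A subsequence converges to a geodesic $\gamma$
with the endpoints of $\Gamma$ such that
\begin{equation}\label{eq:minimizer}
 \gamma\ \text{is minimizing in }D',\qquad
 \mathfrak l(\gamma)\le\mathfrak l(\Gamma).
\end{equation}
It is embedded. Two such geodesics are disjoint if their endpoints are
distinct and occur in the same order on both arcs. Otherwise they would
cross twice, and exchanging segments would give a minimizer with a
corner.

For the first pair take $L=0$ and $D'=\{r\le r_*\}$, whose sides are
geodesics. Let $\gamma_0^\pm$ be minimizers from $z=\pm R_0^2(1-\eps)$ to
the points of the outer arc with $\cos\theta=\pm(1-\eps)$. A geodesic in
$Q$ which touches the axis is contained in it, so these are rays.
Comparison with a fixed curve followed by a radial segment gives
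$\mathfrak l(\gamma_0^\pm)\le r_*+o(r_*)$. As $r_*\to\infty$ their
initial slopes are bounded, and by minimality so are their reduced
lengths within any fixed radius. Every limit is again a geodesic in $Q$
starting off the axis. Hence, within any fixed radius, the region $D_0$
between them stays a distance from the axis that is independent of
large $r_*$.

Call $(\zeta,\gamma^+,\gamma^-)$ \emph{admissible} if
$\eps\le\zeta\le1-\eps$ and $\gamma^\pm$ are disjoint embedded stable
$L(\zeta)$-rays in $D_0$ which start at $z=\pm R_0^2\zeta$, end where
$\pm\cos\theta\ge\eps^2$, and have reduced length at most $2r_*$. The
first pair is admissible. On an admissible pair we have $u_L\ge c_0$.
This holds near $H$ because $u_L=e$ on $H$, beyond a fixed radius
because $U_L\to1$ by Lemma~\ref{lem:rays}(ii), and on the rest by
Lemma~\ref{lem:rays}(iii). On the part of the outer arc in $D_0$ we have
$u_L=1+o(1)$. The maximum principle for \eqref{eq:u-equation} now gives
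\begin{equation}\label{eq:u-bound}
 u_L\ge c_0\quad\text{between $\gamma^+$ and $\gamma^-$}.
\end{equation}
A ray passes through the horizon collar once and through $\{r\ge r_1\}$
once. The first passage contributes a bounded amount to its reduced
length and to its affine length, and the second contributes
$r_*+o(r_*)$ to each. In between, $U_L$ is bounded below. The total
affine length $\lambda_*$ therefore satisfies
\begin{equation}\label{eq:affine-length}
 \lambda_*\le r_*+C\bigl(\mathfrak l(\gamma^\pm)-r_*\bigr)_++o(r_*).
\end{equation}

For fixed $r_*$, these bounds and the bound on initial slopes make the
admissible pairs smoothly precompact. The limits are still embedded and
disjoint. Indeed, a transverse intersection would persist in the
approximating pairs. A tangency is excluded by uniqueness of geodesics,
since each ray leaves $H$ only once and the two initial points differ.
The two rays of an admissible pair thus have disjoint tubular
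neighbourhoods of uniform size.

Suppose the pair $\gamma_k^\pm$ is admissible. Vary each ray into $D_k$
by curves $\Gamma_t$ with initial beam area $A_{\zeta_k}$, letting the
endpoints slide along $H$ and the outer arc. By \eqref{eq:graph-area}
and \eqref{eq:label-relations}, the variation field is smooth at $H$
and $|\partial_tz|=R_0^2$ there. We may thus take the initial point of
$\Gamma_t$ to be $z=\pm R_0^2(\zeta_k-t)$. Precompactness allows these
variations to be chosen with uniform smooth bounds. For small $\delta$
they foliate two disjoint strips, on which (c) holds. Moreover,
\eqref{eq:u-bound} gives $u_{L(\zeta_{k+1})}>0$ on $D_k$.

By Lemma~\ref{lem:displacement} and \eqref{eq:strict}, the region $D'$
between the two curves $\Gamma_\delta$ has strictly convex sides for
$q_{L(\zeta_{k+1})}$ when $\delta$ is small. The required smallness is
uniform up to $H$. Near $H$ the curvature towards $D'$ has the sign of
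$\mp(x''-\mathcal G)$. Comparing leading coefficients in
\eqref{eq:graph-area} shows that the $t$ derivative of this smooth
expression is $\mathcal JA_{\zeta_k}$ times a factor that is smooth and
positive up to $H$. Let $\gamma_{k+1}^\pm$ be the minimizers
\eqref{eq:minimizer} in $D'$ with the endpoints of the two curves
$\Gamma_\delta$. They are disjoint. By strict convexity they meet
$\partial D'$ only at their ends, so they are stable. Let $D_{k+1}$ be
the region between them, and set $\zeta=\zeta_{k+1}$ on
$D'\setminus D_{k+1}$.

It remains to check the bounds on length and endpoints. The first
variation of $\mathfrak l(\Gamma_t)$, measured with $L(\zeta_k-t)$, has
three parts. The endpoint on $H$ contributes at most $C$. The increase
of $L$ contributes at most $C$ in the collar, by
\eqref{eq:length-element}, and a nonpositive amount elsewhere, since
$\partial_LU_L\le0$. The outer endpoint contributes $o(1)$ times its
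speed, by Lemma~\ref{lem:rays}(ii). Over all the steps taken so far,
that endpoint has moved monotonically along an arc of length at most
$Cr_*$. Summing and using \eqref{eq:minimizer}, we obtain
\[
 \mathfrak l(\gamma_i^\pm)\le r_*+o(r_*)+O(\delta)
       \qquad(i\le k+1).
\]
For small $\delta$ this is less than $2r_*$, and
\eqref{eq:affine-length} gives $\lambda_*\le r_*+o(r_*)$ for these
rays. At the outer endpoint, AF and Lemma~\ref{lem:rays}(ii) give
\[
 (1+o(1))\,r_*^2\,|\partial_t\cos\theta|
   =A_\zeta(\lambda_*)\le(1+\eps+o(1))r_*^2.
\]
Each step therefore changes $\cos\theta$ by at most
$(1+\eps+\eps^2)\delta$, once $r_*$ and then $N$ are large. Since
\[
 1-\eps-(1+\eps+\eps^2)(1-2\eps)\ge\eps^2,
\]
the new pair is admissible. The induction reaches $k=N$, and we put
$\zeta=\eps$ on $D_N$.
\end{proof}

\section{The Killing two-form and the lower bound}\label{sec:lower}

This section proves Proposition~\ref{prop:lower}. Up to a constant
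factor, the Maxwell action per unit time of the invariant potential
$\varphi\,\mathrm dt-B(\mathrm d\phi-w\,\mathrm dt)$ is
\[
 \mathcal A(\varphi,B)
 =\int_Q\Bigl(\frac sn|\nabla\varphi+B\nabla w|^2
                 -\frac ns|\nabla B|^2\Bigr).
\]
The choice $\varphi=1-n^2$, $B=s^2w$ is the potential
$\mathrm dt+\T^\flat$. We truncate its electric part and leave its
magnetic part free. Fix $0<c<1$ and set
\[
 m=\min(n^2,c),\qquad \varphi=c-m.
\]
Then $\varphi$ has compact support, $0\le\varphi\le c$, and $\varphi=c$
on $H$. Sobolev spaces are defined using $(\rho,x)$ near $H$.

\subsection{The action and the horizon mass}

\begin{lemma}\label{lem:action}
If $B\in H^1$ has compact support disjoint from the axis, with
arbitrary trace on $H$, then $\mathcal A(\varphi,B)\le4cM_H$.
\end{lemma}

\begin{proof}
Near $H$ the area form is comparable to $n^{-1}\mathrm d\rho\,\mathrm dx$,
while $|\nabla\rho|$ and $|\nabla w|$ are $O(n)$. The action is
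therefore continuous in $B$, and we may assume that $B$ is smooth.
Writing $B=s^2\eta$, its integrand is
\[
 \frac sn|\nabla m|^2-2\eta\,\Theta\cdot\nabla m
 +s^2\eta^2\,\Theta\cdot\nabla w-2n\nabla s\cdot\nabla(s^2\eta^2)
 -ns^3|\nabla\eta|^2.
\]
The first term equals $-2s\nabla n\cdot\nabla\varphi$. Integration by
parts, \eqref{eq:reduced}, and $\int_Hs\dd x=2R^2$ give
\begin{align*}
 \int_Q\frac sn|\nabla m|^2
 &=4c\kappa R^2+\int_Q(c-m)(\Theta\cdot\nabla w-2nsV),\\
 -\int_Q2\eta\,\Theta\cdot\nabla m
 &=\int_Q2m\,\Theta\cdot\nabla\eta,\\
 -\int_Q2n\nabla s\cdot\nabla(s^2\eta^2)
 &=-\int_Qs^2\eta^2(\Theta\cdot\nabla w+2nsV).
\end{align*}
The last two identities have no boundary term because $m=n=0$ on $H$.
Adding them and using \eqref{eq:twist}, we obtain
\[
 \mathcal A(\varphi,B)=4cM_H
 -\int_Q\frac{s^3}n\Bigl(m|\nabla(w-\eta)|^2+(n^2-m)|\nabla\eta|^2\Bigr)
 -2\int_QnsV(\varphi+s^2\eta^2).
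\]
Both integrals are nonnegative.
\end{proof}

\subsection{A field aligned with the sweep}

Assume for now that $a>0$. Take the sweep of
Proposition~\ref{prop:sweep} with $\delta<\eps$, and with $r_*$ so large
that $\varphi=0$ on the outer arc. On $D=D_1$ the function $L=L(\zeta)$
is positive, and $u_L>0$ means that
\[
 v=\frac{nL}{s(1-Lw)}<1.
\]
We shall use the identities
\begin{equation}\label{eq:v-identities}
 \frac n{sv}=\frac1L-w,\qquad
 \frac ns(v^{-2}-1)=\frac{nsU_L}{L^2}.
\end{equation}

Choose a measurable orthonormal frame $e_1,e_2$ on $D$ as follows. On
the strips take $e_2=\nabla\zeta/|\nabla\zeta|$. Off the strips take
$e_1=\nabla n/|\nabla n|$ near $H$, and any frame elsewhere. To a
function $B$, with derivatives $B_i=e_i(B)$, associate the vector field
\[
 F=F_1e_1+F_2e_2=v^{-1}B_1e_1+vB_2e_2.
\]
The form $\int_DF\cdot\nabla B$ is uniformly elliptic for fixed $N$. To
see this near $H$, note that $v$ is comparable to $n$, that $e_1$ is
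$\pm(\partial_\rho+O(1)\partial_x)$ times a factor comparable to $n$,
and that $e_2=\pm\partial_x+O(\rho)$ in the coordinates $(\rho,x)$. The
powers of $n$ cancel against the area form.

Let $\chi(\zeta)$ equal one for $\zeta\le1-3\eps$, vanish for
$\zeta\ge1-2\eps$, and be linear in between. Let $B\in H^1(D)$ be the
weak solution of
\begin{equation}\label{eq:Dirichlet}
 \Div F=0,\qquad B=\frac{c\chi L}e\ \text{ on }H\cap D,\qquad
 B=0\ \text{ on the rest of }\partial D.
\end{equation}
The boundary data are Lipschitz, and $B$ is bounded and nonnegative by
the maximum principle. Extend it by zero. The function
\[
 \psi=\varphi-\Bigl(\frac1L-w\Bigr)B-c(1-\chi)
\]
vanishes on $H\cap D$ and is nonpositive on the rest of $\partial D$.
Its positive part $\psi_+$ and the functions $\min(\psi_-,kB)$, $k>0$,
thus belong to $H^1_0(D)$. Testing \eqref{eq:Dirichlet} with them gives
\[
 \int_DF\cdot\nabla\psi_+=0,\qquad
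 \int_{\{\psi_-<kB\}}F\cdot\nabla\psi_-\le0.
\]
Let $k\to\infty$. Since $F=0$ almost everywhere on $\{B=0\}$, we get
\begin{equation}\label{eq:flux-sign}
 \int_DF\cdot\nabla\psi\ge0.
\end{equation}

We now bound the action from below. Its integrand is nonnegative
outside $D$. Inside $D$ we use
\begin{gather*}
 \frac sn|\nabla\varphi+B\nabla w|^2
 \ge2F\cdot(\nabla\varphi+B\nabla w)-\frac ns|F|^2,\\
 |F|^2+|\nabla B|^2=\frac2vF\cdot\nabla B-(v^{-2}-1)(B_1^2+F_2^2),\\
 \nabla\varphi+B\nabla w-\Bigl(\frac1L-w\Bigr)\nabla B
 =\nabla\psi+\Bigl(\frac{2yB}{L^2}-c\chi'\Bigr)\nabla\zeta.
\end{gather*}
Together with \eqref{eq:v-identities} and \eqref{eq:flux-sign}, these give
\[
 \mathcal A(\varphi,B)\ge\int_D\Bigl[
 \frac{nsU_L}{L^2}(B_1^2+F_2^2)
 +2\Bigl(\frac{2yB}{L^2}-c\chi'\Bigr)F\cdot\nabla\zeta\Bigr].
\]
Off the strips this integrand is nonnegative, and we discard it. On a
strip the area form is
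$\sqrt{U_L}\,|\nabla\zeta|^{-1}\mathrm d\lambda\,\mathrm d\zeta$. Put
$A=\sigma/|\nabla\zeta|$ and $B=cLp$. Minimizing the integrand over
$F_2$, we arrive at
\begin{equation}\label{eq:ray-integrals}
 \mathcal A(\varphi,B)\ge c^2\sum_\pm\int_\eps^{\zeta_1}
 \int_0^{\lambda_*}\Bigl(A\dot p^2-\frac{(2yp-L\chi')^2}A\Bigr)
 \dd\lambda\dd\zeta.
\end{equation}
The sum is over the two families of strips. On almost every level
curve, $p(0)=\chi/e$ and $p(\lambda_*)=0$.

\subsection{The estimate on each ray}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Suppose first that $a>0$. Put $\widehat r=r_++\lambda$ and
$A^0=\widehat r^2+y^2$. Since $r_\eps>r_+$,
Proposition~\ref{prop:sweep}(c) gives $A\ge A^0$ for large $N$. The
integrand in \eqref{eq:ray-integrals} increases with $A$, so we may
replace $A$ by $A^0$. If $f>0$ solves
\begin{equation}\label{eq:Sturm}
 \frac{\mathrm d}{\mathrm d\lambda}(A^0\dot f)+\frac{4y^2}{A^0}f=0,
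\end{equation}
then integrating $A^0(\dot p-p\dot f/f)^2\ge0$ gives, for any $p$,
\begin{equation}\label{eq:ground-state}
 \int_0^{\lambda_*}\Bigl(A^0\dot p^2-\frac{4y^2p^2}{A^0}\Bigr)\dd\lambda
 \ge\Bigl[\frac{A^0\dot f}fp^2\Bigr]_0^{\lambda_*}.
\end{equation}
Two positive solutions of \eqref{eq:Sturm} are
\[
 f_0=\frac{\widehat r}{A^0},\qquad
 f_1=\frac{\widehat r^2-y^2}{A^0}+\frac{a^2}{r_+}f_0.
\]

For $\zeta<1-3\eps$ we have $\chi=1$, and the choice $f=f_0$ bounds the
inner integral in \eqref{eq:ray-integrals} below by
$(r_+^2-y^2)/(r_+e^2)$. For $\zeta>1-3\eps$ apply
\eqref{eq:ground-state} to $p-L\chi'/(2y)$ with $f=f_1$. The subtracted
constant is at most $8$ in absolute value, $f_1\ge r_+^2/R_0^2$, and
$A^0\dot f_1$ is bounded. The inner integral is then at least $-C$, with
$C$ depending only on $a$ and $R_0$. Lemma~\ref{lem:action} now yields
\[
 4cM_H\ge2c^2\Bigl(\int_\eps^{1-3\eps}
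       \frac{r_+^2-y^2}{r_+e^2}\dd\zeta-2C\eps\Bigr).
\]
As $\eps\to0$, the function $e$ tends uniformly to $(r_+^2+y^2)/R_0^2$.
Letting also $c\to1$, we conclude that
\begin{equation}\label{eq:lower-R0}
 2M_H\ge\frac{R_0^4}{r_+}\int_0^1
       \frac{r_+^2-a^2\zeta^2}{(r_+^2+a^2\zeta^2)^2}\dd\zeta
 =\frac{R_0^2}{r_+}=\frac{R_0}{\sqrt{1-\Omega^2R_0^2}}.
\end{equation}

If $a=0$, take $B=0$. Each level curve in the strips then contributes
at least
\[
 \int A\dot\varphi^2\dd\lambda
 \ge c^2\Bigl(\int A^{-1}\dd\lambda\Bigr)^{-1}\ge(1-O(\delta))c^2R_0
\]
to the action, and the same limits give \eqref{eq:lower-R0}.

If $\Omega R\ge1$, we could let $R_0\uparrow1/\Omega$ in
\eqref{eq:lower-R0}, which is impossible because $M_H$ is finite. Hence
$\Omega R<1$, and we may take $R_0=R$.
\end{proof}

\section{The upper bound at the bifurcation sphere}\label{sec:upper}

We turn to Proposition~\ref{prop:upper}. From now on $R_0=R$, and the
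quantities in \eqref{eq:labels} are regarded as functions of $z$ through
$\zeta=|z|/R^2$. For a curve starting on $H$ as a smooth graph, put
\[
 P=\kappa\,\frac{\mathrm dz}{\mathrm d\rho}\Big|_{\rho=0}.
\]
We write $P(z)$ for this slope on the ray of the sweep starting at a
node $z=\pm R^2\zeta_k$. By Lemma~\ref{lem:rays}(i), these slopes are
bounded independently of $N$.

\subsection{A Riccati inequality for the slopes}

Consider the variation $\Gamma_t$ of one ray. At $t=0$, formula
\eqref{eq:graph-area} reads
\begin{gather*}
 A_\zeta=\frac{sb}{s|_H}\,\kappa\alpha\dot\rho\,|\partial_tz|,\\
 (\kappa\alpha\dot\rho)^2
 =e^2+\frac{2\rho}X\Bigl(2eL\varpi-\kappa L^2
             -\frac{e^2P^2}\kappa\Bigr)+O(\rho^2).
\end{gather*}
Take the logarithmic derivative of the first identity in $\rho$ at $H$.
On the left we obtain $2r_\eps/(R^2e^2)$, because $\dot\rho=e$ and
$A_\zeta(0)=eR^2$. On the right we use the second identity and
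\eqref{eq:area-expansion}. The terms containing $\varpi$ and $L$ form a
square, and we find $\partial_tP=\mathcal F(z,P)\,\partial_tz$, where
\begin{equation}\label{eq:Riccati}
 \mathcal F(z,P)=\frac{P^2}X+\frac{2\kappa r_\eps}{R^2e^2}
 +\frac1X\Bigl(\varpi-\frac{\kappa L}e\Bigr)^2-K+\mu.
\end{equation}

The next ray starts at the same point as $\Gamma_\delta$ and lies on the
side towards which the sweep is moving. Its slope is therefore no
greater than that of $\Gamma_\delta$ when $z>0$, and no smaller when
$z<0$. In both cases, for adjacent nodes $z_-<z_+$ of the same sign,
\[
 P(z_+)-P(z_-)\ge(z_+-z_-)\mathcal F-O(\delta^2),
\]
with $\mathcal F$ evaluated at the node nearer to the pole. Evaluating
at that same node, and writing $e_z=\mathrm de/\mathrm dz$, we deduce
\begin{equation}\label{eq:discrete}
 \bigl[eP\bigr]_{z_-}^{z_+}
 \ge(z_+-z_-)(e_zP+e\mathcal F)-O(\delta^2).
\end{equation}

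We also need to control the first and last rays, with constants
independent of $\eps$. The first two have $L=0$, so
Lemma~\ref{lem:rays}(i) applies with $I=H$. Since
$\mathrm dz=\sqrt X\,\mathrm dx$, it gives
\begin{equation}\label{eq:polar-slopes}
 |P(\pm R^2(1-\eps))|\le C\sqrt\eps.
\end{equation}
The last two have the same value of $L$ and start in the fixed interval
$I=\{|z|\le R^2/2\}$. They solve the same equation
\eqref{eq:graph-equation} on $[0,\rho_0]$ with bounded slopes. The
difference $d$ of their $z$ coordinates is thus a positive solution of
a linear homogeneous second-order equation with bounded coefficients.
Positivity on a fixed interval implies $d'(0)\ge-Cd(0)$, that is,
\begin{equation}\label{eq:middle-slopes}
 P(R^2\eps)-P(-R^2\eps)\ge-C\eps.
\end{equation}

\subsection{Integration over the horizon}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Put $\omega=\Omega r_+/R^2$. In \eqref{eq:Riccati} and
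\eqref{eq:discrete} use the elementary bounds
\[
 e_zP+\frac{eP^2}X\ge-\frac{Xe_z^2}{4e},\qquad
 \frac eX\Bigl(\varpi-\frac{\kappa L}e\Bigr)^2
 \ge2\omega\Bigl(\varpi-\frac{\kappa L}e\Bigr)-\frac{\omega^2X}e.
\]
Sum \eqref{eq:discrete} over both families of nodes. The function $e$
is even and at most one, so \eqref{eq:polar-slopes} and
\eqref{eq:middle-slopes} bound the telescoping sum by $C\sqrt\eps$. Let
$N\to\infty$ and then $\eps\to0$. We obtain
\begin{equation}\label{eq:integrated}
 0\ge\int_H\Bigl[e(\mu-K)-\frac Xe\Bigl(\frac{e_z^2}4+\omega^2\Bigr)
 +\frac{2\kappa r_+}{R^2e}
 +2\omega\Bigl(\varpi-\frac{\kappa L}e\Bigr)\Bigr]\dd z,
\end{equation}
where now
\[
 e=1-\Omega L=\frac{r_+^2+\Omega^2z^2}{R^2},\qquad e(\pm R^2)=1,\qquad
 \tfrac12ee_{zz}=\tfrac14e_z^2+\omega^2.
\]
By \eqref{eq:profile},
\[
 -\int_HeK\dd z=-2+\frac12\int_He_{zz}X\dd z.
\]
The terms containing the unknown profile $X$ therefore cancel in
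\eqref{eq:integrated}. The two terms containing $\kappa$ add up to the
constant $2\kappa r_+/R^2$, and $\int_H\varpi\dd z=4J$. What remains is
\[
 2\ge\int_He\mu\dd z+4\kappa r_++\frac{8\Omega Jr_+}{R^2}
   =\int_He\mu\dd z+\frac{4r_+}{R^2}M_H.\qedhere
\]
\end{proof}

\appendix

\section{Estimates for the rays}\label{app:rays}

We prove the three parts of Lemma~\ref{lem:rays} in turn. Only the
third uses the field equations.

\subsection{The horizon collar}

Work over an interval slightly larger than $I$, or over the doubled
horizon when $L=0$. There $n^2U_L=e^2+O(n^2)$ is smooth in $(\rho,x)$,
and \eqref{eq:motion} gives
\[
 \ddot n=\nabla^2n(\dot\gamma,\dot\gamma)
       +\tfrac12\nabla n\cdot\nabla U_L
       =-\kappa^2e^2n^{-3}+O(n^{-2}).
\]
In a thin collar we thus have $\ddot n\le-c_0n^{-3}$. On a segment where
$n$ is monotone with maximum $n_1$, it follows that
\begin{equation}\label{eq:collar-speed}
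 \dot n^2\ge c_0(n^{-2}-n_1^{-2}).
\end{equation}
The $q$-length of this segment is $\int\sqrt{U_L}\,|\dot n|^{-1}\mathrm dn
\le Cn_1$. For small $\rho_0$ the geodesics in the statement therefore
stay over the larger interval while they are in the collar. Concavity
of $n$ shows that a geodesic with $\dot n\le0$ reaches $H$ at finite
$\lambda$. A geodesic which reaches $\rho=2\rho_0$ must have $\dot n>0$
until it does so, and its backward continuation reaches $H$.

For such a geodesic the momentum $p_x=b^2\dot x$ satisfies
\[
 \dot p_x=\tfrac12\partial_xU_L+\alpha\alpha_x\dot n^2+bb_x\dot x^2
       =O(1+p_x^2),
\]
since $\partial_xU_L=O(1)$ and $\alpha_x=O(n^2)$. As
$|p_x|\le C\sqrt{U_L}$, its derivative with respect to $q$-arclength is
$O(1+|p_x|)$. It is bounded at $\rho=2\rho_0$, hence throughout the
collar by Gronwall's inequality. By \eqref{eq:collar-speed},
$\dot\rho$ is bounded below for $\rho\le\rho_0$. The slope
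$x'=\dot x/\dot\rho$ is therefore bounded there, and
\eqref{eq:graph-equation} extends the graph smoothly to $\rho=0$. This
proves (i).

\subsection{The asymptotic end}

By AF, a null geodesic of unit energy satisfies
$|\dot{\mathbf x}|=1+O(r^{-1})$ and $\ddot{\mathbf x}=O(r^{-2})$ for
large $r$. Hence
\[
 \frac{\mathrm d^2}{\mathrm d\lambda^2}r^2=2+O(r^{-1}),
\]
and we choose $r_1$ so that this is at least one for $r\ge r_1$. If the
geodesic crosses $r=r_1$ outwards at $\lambda=0$, then
$r^2\ge r_1^2+\lambda^2/2$. Inserting this bound in the error term and
integrating gives $r=\lambda+O(\log\lambda)$ and
$\dot r=1+O(\lambda^{-1}\log\lambda)$ for large $\lambda$, uniformly.
The speed tends to one, so the tangential velocity tends to zero. This
proves (ii).

\subsection{The centrifugal barrier}

Write $u=u_L$ and $q_L=u\,\widetilde q$, where
$\widetilde q=n^{-2}u_L^*q$. On $\mathcal K'$ the metrics $\widetilde q$
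form a compact smooth family, and in this subsection we use them for
all norms and for the arclength $l$. Equation~\eqref{eq:u-equation}
takes the form $\Delta u=Y\cdot\nabla u$ with $Y$ bounded. The Gauss
curvature $K_L$ of $q_L$ therefore satisfies
\[
 uK_L=\widetilde K-\tfrac12\Delta\log u
      \ge\tfrac14|\nabla\log u|^2-C.
\]
A stable geodesic as in (iii), passing through $\mathcal K$ at $l=0$,
remains in $\mathcal K'$ for $|l|\le2l_0$, with $l_0>0$ uniform. Its
stability inequality is
\[
 \int K_Lf^2u^{1/2}\dd l\le\int(\partial_lf)^2u^{-1/2}\dd l.
\]
Take $f=u^{1/4}\eta$, where $\eta$ is a cutoff equal to one on
$[-l_0,l_0]$. The right side is at most
$\int\bigl(2(\partial_l\eta)^2+\tfrac18\eta^2|\nabla\log u|^2\bigr)\dd l$,
and absorbing the last term gives
\begin{equation}\label{eq:log-bound}
 \int_{-l_0}^{l_0}|\nabla\log u|^2\dd l\le C.
\end{equation}
Thus $u$ is comparable on this segment to its value at $l=0$. The
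$\widetilde q$-curvature of the segment has size
$\frac12|\partial_\nu\log u|$, so it is bounded in $L^2$.

Suppose that the value of $u$ at $l=0$ tends to zero along a sequence of
such geodesics. After passing to a subsequence, the numbers $L$ converge
and the segments converge in $C^1$ to a curve of unit speed. By
\eqref{eq:log-bound}, both $u_L$ and $\nabla u_L$ vanish on the limit
curve, for the limiting $L$. In particular $L>0$, so $u_L$ is unbounded
near the axis and is not constant. By the theorem of Hartman and
Wintner~\cite{HW}, a nonconstant solution of $\Delta u=Y\cdot\nabla u$
with smooth coefficients on a connected surface has only isolated
critical points. This contradiction proves (iii).

\end{document}
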